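\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\epsilon}
\newcommand{\ess}{\mathrm{ess}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Dimension-continuity and Hall's ray for badly approximable matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\delta(c)$ be the Hausdorff dimension of the set of real $m\times n$ matrices with Lagrange constant at least $c$. For all $m,n$ and all norms, we show that $\delta$ is locally H\"older continuous on the interval where it exceeds $mn-1/4$. If $mn>1$, every $c$ in this interval is the exact Lagrange constant of a set of matrices of dimension $\delta(c)$. Thus the Lagrange spectrum contains an interval $[0,c_*)$ in every dimension.
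\end{abstract}

\maketitle

\section{Introduction and main results}

Fix norms on $\R^m$ and $\R^n$, both written $|\cdot|$. The quality of rational approximation to a real $m\times n$ matrix $A$ is measured by its \emph{Lagrange constant}
\[ L(A)=\liminf_{q\in\Z^n,\ |q|\to\infty}\ \min_{p\in\Z^m}|Aq+p|^m|q|^n .\]
The set of values of $L$ is the \emph{Lagrange spectrum}, and the associated \emph{dimension function} is
\[ \delta(c)=\dim_H\{A: L(A)\ge c\}\qquad(c>0).\]

For $m=n=1$, continued fractions give a detailed picture. The spectrum contains an interval with endpoint $0$, known as Hall's ray \cite{Ha}, and $\delta$ is continuous by a theorem of Moreira \cite{Mo}. Much less is known for $mn>1$. Schmidt \cite{Sc} proved that $\delta(c)\to mn$ as $c\to0$. The rate was estimated by Broderick and Kleinbock \cite{BK}, and Simmons \cite{Si} showed that $mn-\delta(c)$ is asymptotic to a constant multiple of $c$. Recently, Kleinbock \cite{Kl} obtained a density theorem for the spectrum. To our knowledge, it has remained open whether the spectrum contains an interval, and $\delta$ has not been shown to be continuous at any $c$ with $\delta(c)>0$.

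Both questions concern a dynamical system with a hole. Put $d=m+n$ and $D=mn$, let $G=SL_d(\R)$, and let $X=G/SL_d(\Z)$ be the space of unimodular lattices, with Haar measure $\mu$. For $v=(v_1,v_2)\in\R^m\times\R^n$ write $\|v\|=\max\{|v_1|,|v_2|\}$, and set
\[ g_t=\diag(2^{nt/d}I_m,\,2^{-mt/d}I_n),\quad u_A=\begin{pmatrix}I_m&A\\0&I_n\end{pmatrix},\quad \sys(x)=\min_{v\in x\setminus\{0\}}\|v\|^d .\]
The Dani correspondence \cite{Da} states that
\begin{equation}\label{eq:dani}
L(A)=\liminf_{t\to\infty}\sys(g_tu_A\Z^d).
\end{equation}
The hole is the complement of the compact set $K_c=\{\sys\ge c\}$. The survivors up to time $t$ and the \emph{escape rate} are
\[ S_c(t)=\{y: g_\tau y\in K_c\text{ for }0\le\tau\le t\},\qquad \kappa(c)=-\limsup_{t\to\infty}\frac1t\log_2\mu(S_c(t)).\]

For piecewise monotonic interval maps, Bandtlow and Rugh \cite{BR} proved that positive topological entropy depends H\"older continuously on the hole, however large the hole is. They put the hole into the weight of a transfer operator and bound the essential spectral radius uniformly in the hole. Once the leading eigenvalue lies above this bound, it is stable by the theorem of Keller and Liverani \cite{KL}. No mixing is required, since a multiple eigenvalue only lowers the H\"older exponent.

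In this article we carry their idea over to the flow $g_t$. The obstacle is that for $mn>1$ the flow has neutral directions besides its own, and these can destroy continuity. For example, take $(x,y)\mapsto(2x,y+\omega)$ on the torus, with $\omega$ irrational and hole $\{0<y<a\}$. The entropy is $\log2$ for $a=0$, while nothing survives for $a>0$. We rule out such behaviour by using the fact that the matrices $g_tu_A$ expand every nonzero cotangent vector for most $A$.

\begin{theorem}\label{thm:A}
For all $m,n\ge1$ and all norms, we have
\[ \max\{\delta(c),D-\tfrac14\}=D-\min\{\kappa(c),\tfrac14\}\qquad(c>0),\]
and this function of $c$ is continuous. The set where $\delta(c)>D-\frac14$ is an interval $(0,c_*)$ with $c_*>0$, and $\delta$ is locally H\"older continuous on it.
\end{theorem}

\begin{theorem}\label{thm:B}
If $mn>1$, then for every $c\in(0,c_*)$
\[ \dim_H\{A:L(A)=c\}=\delta(c).\]
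In particular, the Lagrange spectrum contains $[0,c_*)$.
\end{theorem}

As an illustration, take any norm on $\R^2$. Every sufficiently small $c>0$ is the value of $\liminf q\dist(qA,\Z^2)^2$ for a set of vectors $A\in\R^2$ of dimension greater than $7/4$. The threshold $1/4$ comes from the method, and we make no claim about continuity of $\delta$ or intervals in the spectrum beyond $c_*$.

Several other ideas are borrowed. Our operators form a smoothed version of the Hofbauer tower used in \cite[Section~6]{BR}, written as an operator renewal equation in the manner of \cite{Sa}. Deducing an essential spectral gap on a Sobolev space from average expansion of covectors is due to DeWitt and Dolgopyat \cite{DD}, and the expansion estimate is of the type introduced in \cite{EMM}. Varying the Lagrange constant by means of the centraliser of the flow is an idea from \cite{Kl}.

Section~\ref{sec:setup} constructs the transfer operators and estimates their norms. Section~\ref{sec:pert} contains the perturbation lemma, which is applied to the escape rate in Section~\ref{sec:escape}. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{sec:dim} and~\ref{sec:hall}.

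\section{Setup}\label{sec:setup}

We identify the $m\times n$ matrices with $\R^D$ and give this space the operator norm. Let $R$ be the diameter of $[0,1]^D$. We give $G$ the right-invariant metric defined by the Hilbert--Schmidt norm, and take $\mu$ to be the induced volume on $X$. Then $\log\sys$ is Lipschitz. In the trivialisation of $TX$ by the Lie algebra, the derivative of $x\mapsto gx$ is $\Ad(g)$.

Fix a compact interval $J\subset(0,\infty)$, numbers $0<\eta<s<1/4$ and a large integer $T$. Put $N=2^T$ and let $c\in J$. Constants $C$ may depend on $m$, $n$, the norms, $J$ and $s$. Constants $C_T$ may also depend on $T$.

Let $\cD_k=[0,1)^D\cap N^{-k}\Z^D$. For $a\in\cD_k$ put
\[ Q_k(a)=a+N^{-k}[0,1)^D,\qquad h_{k,a}=g_{kT}u_a ,\]
and for $i\le k$ let $a_i\in\cD_i$ be given by $Q_k(a)\subset Q_i(a_i)$. Since $g_tu_Ag_{-t}=u_{2^tA}$, we have
\[ g_{kT}u_{a+N^{-k}B}=u_Bh_{k,a},\qquad h_{l,a'}h_{k,a}=h_{k+l,\,a+N^{-k}a'}.\]
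Thus $h_{k,a}x$ is the base point of the cube $\{u_Ax:A\in Q_k(a)\}$ after it has been expanded to unit size.

Call a nonzero vector $v$ \emph{bad} if $|v_1|^m|v_2|^n<c$. This property is invariant under $g_t$. For $v_2\ne0$ define the \emph{level} and the \emph{margin} of $v$ by
\[ b(v)=\frac dm\log_2|v_2|,\qquad \Delta(v)=\frac{|v_1|}{|v_2|}-c^{1/m}2^{-b(v)},\]
and put $b(v)=-\infty$ if $v_2=0$. Then $b(u_Av)=b(v)$ and $b(g_tv)=b(v)-t$. A vector of finite level is bad exactly when $\Delta(v)<0$. By the Hahn--Banach theorem,
\begin{equation}\label{eq:margin}
\Delta(u_Av)=\dist\bigl(A,\{B:v_1+Bv_2=0\}\bigr)-c^{1/m}2^{-b(v)},
\end{equation}
so the margin is $1$-Lipschitz in $A$.

We shall accept a cube when it is safely outside the hole, and defer the decision when it is near the boundary. Let $\phi(t)=\min\{1,\max\{0,t\}\}$, and let $I_k^j=[-T-j,(k-1)T+j]$ for $j=0,1,2$. For $k\ge1$ and $a\in\cD_k$ define
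\begin{align*}
\alpha_{k,a}(x)&=\inf_v\max\bigl\{\phi(N^k\Delta(u_av)-R),\ \phi(\dist(b(v),I_k^0))\bigr\},\\
\bar\alpha_{k,a}(x)&=\inf_v\max\bigl\{\phi(N^k\Delta(u_av)+R+1),\ \phi(\dist(b(v),I_k^1))\bigr\},
\end{align*}
where $v$ runs over the vectors of $x$ of finite level. Put $\beta_{k,a}=\bar\alpha_{k,a}(1-\alpha_{k,a})$.

\begin{lemma}\label{lem:weights}
The weights have the following properties.
\begin{enumerate}[(a)]
\item We have $\alpha_{k,a}(x)+\beta_{k,a}(x)\le1$. Equality holds if, for some $A\in Q_k(a)$, the lattice $u_Ax$ has no bad vector with level in $I_k^2$.
\item If $\alpha_{k,a}(x)>0$ and $A\in Q_k(a)$, then $u_Ax$ has no bad vector with level in $I_k^0$.
\item If $\beta_{k,a}(x)>0$ and $A\in Q_k(a)$, then
\[ \bigl|\inf\{\Delta(u_Av):v\in x,\ b(v)\in I_k^1\}\bigr|\le(2R+1)N^{-k}.\]
\item Both $\alpha_{k,a}$ and $\beta_{k,a}$ are $C_TN^k$-Lipschitz in $(x,c)\in X\times J$.
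\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a)--(c) follow from the definitions and the bound $|\Delta(u_Av)-\Delta(u_av)|\le RN^{-k}$ for $A\in Q_k(a)$. In (a), the hypothesis gives $\bar\alpha_{k,a}(x)=1$.

For (d), consider the maximum associated with a single vector $v$. Where it is less than $1$ we have $b(v)\ge-T-2$ and $|v_1|\le C_T|v_2|$. In this region $b(v)$ and $\Delta(u_av)$ change at rate at most $C_T$ when $c$ varies or $v$ is moved by $G$. So each maximum is $C_TN^k$-Lipschitz, and so is the infimum.
\end{proof}

The next two lemmas show that long deferrals are rare. For $j\in\Z$ write $j^+=\max\{j,0\}$ and
\[ f_j(A)=\inf\{\Delta(u_Av):v\in x,\ j\le b(v)\le j+1\}.\]

\begin{lemma}\label{lem:shell}
If $Q$ is a cube of side $\ell=2^{-j^+}$, then for all $x\in X$ and $\eps>0$
\[ \Leb\{A\in Q:|f_j(A)|\le\eps\}\le C\eps\ell^{D-1}.\]
\end{lemma}

\begin{proof}
Put $\varrho=c^{1/m}\ell/2$. We may assume $\eps\le\varrho/2$. Each radius $c^{1/m}2^{-b(v)}$ in \eqref{eq:margin} is at least $\varrho$. Let $F$ be the union of the closed neighbourhoods of radius $c^{1/m}2^{-b(v)}-\varrho$ of the corresponding affine spaces. Then $\dist(\cdot,F)=\max\{f_j+\varrho,0\}$. Points of $F$ further than $2\varrho$ from $Q$ play no role, and we discard them.

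Let $V(t)=\Leb\{\dist(\cdot,F)<t\}$. We use Kneser's inequality \cite{Kn}, namely $V(\lambda t)\le\lambda^DV(t)$ for $\lambda\ge1$. For finite $F$ it holds in any norm, because the Voronoi cells, with ties broken by a fixed ordering, are star-shaped about their centres. The general case follows by exhausting a countable dense subset of $F$. The measure in question is therefore at most
\[ V(\varrho+2\eps)-V(\varrho-\eps)\le C\frac\eps\varrho V(\varrho)\le C\eps\ell^{D-1}.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:tail}
For every $x\in X$, the proportion of $a\in\cD_k$ with $\beta_{i,a_i}(x)>0$ for all $1\le i\le k$ is at most $(CT/N)^k$.
\end{lemma}

\begin{proof}
Let $A\in Q_k(a)$ for such an $a$. By Lemma~\ref{lem:weights}(c), for each $i\le k$ there is an integer $j\in[-T-1,(i-1)T]$ with $|f_j(A)|\le CN^{-i}$. Put $j_0=kT$. As long as $j_{l-1}>0$, apply this with $i=\lceil j_{l-1}/T\rceil$ to obtain $j_l$. We get integers $j_0>j_1>\dots>j_r$, of which only the last is non-positive, such that
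\begin{equation}\label{eq:chain}
|f_{j_l}(A)|\le C2^{-j_{l-1}}\qquad(1\le l\le r).
\end{equation}
The integers $j_0,\dots,j_{r-1}$ lie in distinct intervals $((i-1)T,iT]$. Hence $r\le k$, and there are at most $(T+2)^k$ possible sequences.

Fix one sequence, and let $E$ be the set of $A\in[0,1)^D$ satisfying \eqref{eq:chain}. Since $f_{j_l}$ is $1$-Lipschitz, Lemma~\ref{lem:shell} shows that each dyadic cube of side $2^{-j_l^+}$ contains at most $C2^{(j_{l-1}-j_l^+)(D-1)}$ dyadic cubes of side $2^{-j_{l-1}}$ meeting $E$. Multiplying over $l$ gives $\Leb(E)\le C^kN^{-k}$.
\end{proof}

Choose a compactly supported Lipschitz function $\chi:X\to[0,1]$, independent of $T$, such that
\[ \chi(u_{-B}y)=1\qquad(B\in[0,1]^D,\ y\in K_{\min J}).\]
Define the \emph{transfer operators}
\begin{align*}
\cR_{k,c}F(x)&=N^{-kD}\sum_{a\in\cD_k}w_{k,a}(x)F(h_{k,a}x),\\
w_{k,a}(x)&=\chi(x)\,\chi(h_{k,a}x)\,\alpha_{k,a}(x)\prod_{i=1}^{k-1}\beta_{i,a_i}(x).
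\end{align*}
They only involve the support of $\chi$. Embed a neighbourhood of this support isometrically in a closed Riemannian manifold $Y$, for instance by doubling a compact domain. We let the operators act on the Sobolev space $H^s=H^s(Y)$, with norm $\|\Lambda F\|_{L^2}$, where $\Lambda=(1+\nabla^*\nabla)^{s/2}$.

We use the following standard facts (see, for example, \cite{Ta}).
\begin{itemize}
\item Interpolation gives $\|\cT\|_{H^s}\le\|\cT\|_{L^2}^{1-s}\|\cT\|_{H^1}^s$ for any operator $\cT$ bounded on $L^2$ and $H^1$.
\item The operator $\Lambda$ is pseudodifferential, with principal symbol $|\xi|^s$.
\item Principal symbols multiply under composition, and transform as functions on the cotangent bundle under diffeomorphisms.
\item A classical pseudodifferential operator of order $0$ has essential norm on $L^2$ equal to the supremum of the modulus of its principal symbol.
\end{itemize}
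Here the essential norm $\|\cdot\|_\ess$ is the distance to the compact operators.

\begin{proposition}\label{prop:norm}
For $0\le\gamma\le1/2$ and $c,c'\in J$ we have
\begin{align*}
\|\cR_{k,c}\|_{H^s}&\le C_T(CT)^kN^{(s-1/2)k},\\
\|\cR_{k,c}-\cR_{k,c'}\|_{H^s}&\le C_T(CT)^kN^{(s+\gamma-1/2)k}|c-c'|^\gamma .
\end{align*}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:tail}, at each $x$ at most a proportion $\theta=(CT/N)^{k-1}$ of the weights $w_{k,a}$ are nonzero. The same holds almost everywhere for their gradients, since the gradient of a Lipschitz function vanishes almost everywhere on its zero set. The weights are $C_TN^k$-Lipschitz in $(x,c)$, and $\|\Ad(h_{k,a})\|\le CN^k$. The Cauchy--Schwarz inequality and the invariance of $\mu$ therefore give
\begin{gather*}
\|\cR_{k,c}\|_{L^2}\le\sqrt\theta,\qquad \|\cR_{k,c}\|_{H^1}\le C_T\sqrt\theta\,N^k,\\
\|\cR_{k,c}-\cR_{k,c'}\|_{L^2}\le C_T\sqrt\theta\,\min\{1,N^k|c-c'|\}.
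\end{gather*}
Both assertions follow by interpolation, as $\gamma\le1-s$.
\end{proof}

The following estimate replaces the Lasota--Yorke inequality of \cite{BR}. Note that its constant does not depend on $T$.

\begin{proposition}\label{prop:ess}
On $H^s$ we have $\|\cR_{k,c}\|_\ess\le CN^{-sk}$.
\end{proposition}

\begin{proof}
We first show that every nonzero traceless $d\times d$ matrix $\xi$ satisfies
\begin{equation}\label{eq:expand}
N^{-kD}\sum_{a\in\cD_k}\|\Ad(h_{k,a})\xi\|^{-2s}\le CN^{-2sk}\|\xi\|^{-2s}.
\end{equation}
The upper right block of $\Ad(g_{kT}u_A)\xi$ is $N^kp_\xi(A)$, where
\[ p_\xi(A)=\xi_{12}+A\xi_{22}-\xi_{11}A-A\xi_{21}A .\]
If $p_\xi$ vanishes identically, then $\xi_{12}=0$, $\xi_{21}=0$ and $A\xi_{22}=\xi_{11}A$ for all $A$. This makes $\xi$ scalar, and hence zero. So for $\|\xi\|=1$, compactness shows that some entry $p$ of $p_\xi$ has supremum at least $1/C$ on the unit cube. As $p$ has degree at most $2$, the Remez inequality \cite{BG} gives
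\[ \Leb\{A\in[0,1]^D:|p(A)|\le\eps\}\le C\eps^{1/2}.\]
Since $2s<1/2$, the integral of $|p|^{-2s}$ over the cube is at most $C$. Finally, $\|\Ad(g_{kT}u_A)\xi\|\le C\|\Ad(h_{k,a})\xi\|$ for $A\in Q_k(a)$, and \eqref{eq:expand} follows.

Mollifying the weights changes $\cR_{k,c}$ arbitrarily little on $L^2$ and keeps it bounded on $H^1$. By interpolation we may therefore assume that the $w_{k,a}$ are smooth, with values in $[0,1]$. Put
\[ \cT_aF=w_{k,a}\cdot F\circ h_{k,a},\qquad S_a=\Lambda\cT_a\Lambda^{-1},\qquad S=N^{-kD}\sum_aS_a .\]
By convexity, $SS^*\le N^{-kD}\sum_aS_aS_a^*$ on $L^2$. The operator $S_aS_a^*=\Lambda(\cT_a\Lambda^{-2}\cT_a^*)\Lambda$ is pseudodifferential of order $0$. Identifying covectors with traceless matrices by the trace form, its principal symbol is
\[ w_{k,a}(x)^2\,\|\xi\|^{2s}\,\|\Ad(h_{k,a})\xi\|^{-2s}.\]
Thus \eqref{eq:expand} gives $\|S\|_\ess^2=\|SS^*\|_\ess\le CN^{-2sk}$. Since $S=\Lambda\cR_{k,c}\Lambda^{-1}$, this is the assertion.
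\end{proof}

\section{A perturbation lemma}\label{sec:pert}

Because our weights are Lipschitz in $c$, the operators vary continuously in norm. The Keller--Liverani theorem can then be replaced by a standard determinant argument.

\begin{lemma}\label{lem:pert}
Let $\rho>0$ and $0<\gamma\le1$. Let $\cR_{k,c}$, for $k\ge1$ and $c\in J$, be operators on a complex Hilbert space such that
\[ \sum_k\rho^k\|\cR_{k,c}\|<\infty,\quad \sum_k\rho^k\|\cR_{k,c}\|_\ess<1,\quad \sum_k\rho^k\|\cR_{k,c}-\cR_{k,c'}\|\le C'|c-c'|^\gamma \]
for some $C'$. Put $\cR_c(z)=\sum_kz^k\cR_{k,c}$. Then $(I-\cR_c(z))^{-1}$ is meromorphic in $|z|<\rho$. Let $r(c)$ be the least modulus of a pole, with $r(c)=\rho$ if there is none. Then $r$ is continuous on $J$ and locally H\"older continuous on $\{r<\rho\}$.
\end{lemma}

\begin{proof}
Fix $c_0\in J$. The hypotheses provide a polynomial $\mathcal F(z)$, with finite rank coefficients and $\mathcal F(0)=0$, such that $\mathcal E_c(z)=\cR_c(z)-\mathcal F(z)$ has norm at most some $\theta<1$ for $|z|\le\rho$ and $c$ near $c_0$. We have
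\[ I-\cR_c(z)=\bigl(I-\mathcal F(z)(I-\mathcal E_c(z))^{-1}\bigr)(I-\mathcal E_c(z)).\]
Let $d_c(z)$ be the determinant of the first factor, restricted to the span of the ranges of the coefficients of $\mathcal F$. It is holomorphic in $z$, uniformly $\gamma$-H\"older in $c$, and $d_c(0)=1$. The operator $I-\cR_c(z)$ is invertible exactly when $d_c(z)\ne0$. By Cramer's rule its inverse is meromorphic, and the poles are the zeros of $d_c$. Hurwitz's theorem now shows that $r$ is continuous at $c_0$.

Suppose $r(c_0)<\rho$. Choose a circle $|z|=r_1\in(r(c_0),\rho)$ free of zeros of $d_{c_0}$, and let $p$ be the number of zeros inside it, counted with multiplicity. For $c$ near $c_0$, the function $d_c$ also has $p$ zeros inside. Their power sums are contour integrals of $z^jd_c'/d_c$, so they are $\gamma$-H\"older in $c$. The same then holds for the coefficients of the monic polynomial with these zeros. The set of roots of a monic polynomial of degree $p$ is locally $(1/p)$-H\"older in the coefficients. Hence $r$ is $(\gamma/p)$-H\"older near $c_0$.
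\end{proof}

\section{Local H\"older continuity of the escape rate}\label{sec:escape}

Fix $0<\gamma<1/2-\eta-s$. For $T$ large, Propositions~\ref{prop:norm} and~\ref{prop:ess} show that Lemma~\ref{lem:pert} applies on $H^s$ with $\rho=N^\eta$. We also take $T$ so large that $CT/N\le N^{-\eta}$ in Lemma~\ref{lem:tail}. It remains to identify $r(c)$.

Write $(I-\cR_c(z))^{-1}=\sum_{l\ge0}z^l\cU_l$ near $z=0$. Then
\[ \cU_lF(x)=N^{-lD}\sum_{a\in\cD_l}W_{l,a}(x)F(h_{l,a}x),\]
where $W_{l,a}$ is a sum of products of the weights $w$, one product for each way of writing $l$ as an ordered sum of positive integers.

These weights have a probabilistic meaning. Descend through the cubes containing a given $A$, regarding the unit cube as accepted. A cube lying $i$ generations below the last accepted one is accepted with probability $\alpha_{i,\cdot}$ and deferred with probability $\beta_{i,\cdot}$. Both are evaluated at the base point of the last accepted cube. With the remaining probability the procedure stops. Apart from the factors $\chi$, the number $W_{l,a}(x)$ is the probability that $Q_l(a)$ is accepted. In particular $0\le W_{l,a}\le1$.

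Call $(l,a)$ a \emph{path} from $x$ to $h_{l,a}x$ if $W_{l,a}(x)>0$. A concatenation of paths is a path. Put $Z_l=\int_Y\cU_l1$.

\begin{lemma}\label{lem:paths}
For $T$ large there is $t_0=t_0(T)>0$ with the following properties.
\begin{enumerate}[(a)]
\item If $(l,a)$ is a path from $x$ and $A\in Q_l(a)$, then $g_tu_Ax\in K_c$ for $t_0\le t\le lT-t_0$.
\item For $lT\ge2t_0$ we have
\[ Z_l\le\mu(S_c(lT-2t_0)),\qquad \mu(S_c(lT+2t_0))\le\sum_{k=0}^lZ_{l-k}N^{-\eta k}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $y=u_Ax$. Since $\chi(x)>0$, we have $\sys(y)\ge1/C$. The intervals of levels in Lemma~\ref{lem:weights}(b) for successive accepted cubes fit together. So $y$ has no bad vector with level in $[-T,(l-1)T]$.

Suppose that $\|g_tv\|^d<c$ for some nonzero $v\in y$ and $t_0\le t\le lT-t_0$. Then $v$ is bad and $b(v)\le t+C$. If $t_0\ge T+C$, this forces $b(v)<-T$, that is, $|v_2|<2^{-mT/d}$. Also $|v_1|\le C2^{-nt_0/d}$. For $T$ large this contradicts $\sys(y)\ge1/C$.

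(b) The first inequality follows by integrating (a) over $x$ and $A$, using the invariance of $\mu$.

For the second, consider the pairs $(x,A)\in X\times[0,1)^D$ with $g_tu_Ax\in K_c$ for $-t_0\le t\le lT+t_0$. They form a set of measure $\mu(S_c(lT+2t_0))$. Any bad vector $v$ of finite level satisfies $\|g_tv\|^d<c$ for some $t$ with $|t-b(v)|\le C$: make $|(g_tv)_2|^d$ slightly smaller than $c$. So for $t_0$ large, $u_Ax$ has no bad vector with level in $[-T-2,lT+2]$.

By Lemma~\ref{lem:weights}(a), the procedure along $A$ does not stop in the first $l$ generations. Moreover, $\chi=1$ at all the base points involved. Split according to the last accepted generation $l-k$, integrate over $(x,A)$, and apply Lemma~\ref{lem:tail} to the final $k$ deferrals. This gives the inequality.
\end{proof}

\begin{theorem}\label{thm:escape}
For $c\in J$ we have $r(c)=N^{\min\{\kappa(c),\eta\}}$. Consequently $\min\{\kappa,1/4\}$ is continuous on $(0,\infty)$, and $\kappa$ is locally H\"older continuous on $\{\kappa<1/4\}$.
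\end{theorem}

\begin{proof}
Let $r_0$ be the radius of convergence of $\sum_lZ_lz^l$. Clearly $r_0\ge r(c)$. By positivity, smooth functions $F,F'$ on $Y$ satisfy
\[ \Bigl|\int F'\,\cU_lF\Bigr|\le\|F\|_\infty\|F'\|_\infty Z_l .\]
Hence $\int F'(I-\cR_c(z))^{-1}F$ has no pole in $|z|<\min\{r_0,N^\eta\}$. Smooth functions are dense, so the leading Laurent coefficient at a pole in this disc would vanish. Thus $r(c)=\min\{r_0,N^\eta\}$, and this equals $N^{\min\{\kappa(c),\eta\}}$ by Lemma~\ref{lem:paths}(b).

The remaining assertions follow from Lemma~\ref{lem:pert}, since $J$ and $\eta<1/4$ were arbitrary.
\end{proof}

\section{Application: regularity of the dimension function}\label{sec:dim}

Let $P\subset G$ be the block lower triangular subgroup and $M\subset P$ the block diagonal subgroup. Elements of $M$ commute with $g_t$. Conjugation by $g_t$ multiplies the lower left block of an element of $P$ by $2^{-t}$.

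The map $(p,A)\mapsto pu_A$ is a diffeomorphism onto an open subset of $G$. So for $g$ near $I$ and $A$ in a fixed bounded set we can write
\begin{equation}\label{eq:hol}
u_{\varphi_g(A)}\,g=p_g(A)\,u_A,\qquad p_g(A)\in P .
\end{equation}
As $g\to I$, we have $p_g\to I$ uniformly and $\varphi_g\to\mathrm{id}$ in $C^1$.

We also use the following consequence of the equidistribution of expanding horospheres \cite{KM}:
\begin{equation}\label{eq:dense}
\{g_tu_A\Z^d:t\ge0,\ A\in\R^D\}\text{ is dense in }X.
\end{equation}

\begin{proposition}\label{prop:sandwich}
If $0<c'<c$, then
\[ \delta(c)\le\max\{D-\kappa(c'),0\}\qquad\text{and}\qquad\delta(c')\ge D-\kappa(c).\]
\end{proposition}

\begin{proof}
Write $E_c(x)=\{A\in[0,1]^D:g_tu_Ax\in K_c\text{ for all }t\ge0\}$.

Fix $c''\in(c',c)$. By \eqref{eq:dani}, the set $\{L\ge c\}$ is covered by countably many rescaled copies of sets $E_{c''}(x)$. There are $\eps>0$ and a neighbourhood $O$ of $I$ in $P$ such that $pu_Ax\in S_{c'}(t)$ whenever $p\in O$ and $\dist(A,E_{c''}(x))\le\eps2^{-t}$. The map $(p,A)\mapsto pu_Ax$ has bounded multiplicity on compact sets. So the $\eps2^{-t}$-neighbourhood of $E_{c''}(x)$ has Lebesgue measure at most $C(x)\mu(S_{c'}(t))$. This bounds the upper box dimension of $E_{c''}(x)$ and proves the first inequality.

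For the second we use a magnification argument of Furstenberg \cite{Fu}. Let $0<\theta<\theta'<D-\kappa(c)$. By Fubini's theorem, for infinitely many integers $k$ there is $x_k\in X$ such that
\[ \Leb\{A\in[0,1)^D:u_Ax_k\in S_c(k)\}\ge2^{-(D-\theta')k}.\]
Let $\nu_k$ be normalised Lebesgue measure on this set. Among the dyadic cubes $Q$ of side $2^{-l}$ with $0\le l\le k$, choose one maximising $2^{\theta l}\nu_k(Q)$. The maximum is at least $1$, so $(D-\theta)l\le(D-\theta')k$. Hence $k-l\to\infty$.

Restrict $\nu_k$ to $Q$, normalise it, and rescale $Q$ to the unit cube. The resulting measure gives mass at most $2^{-\theta j}$ to each dyadic cube of side $2^{-j}$ with $j\le k-l$. It is carried by $\{A:u_Ax_k'\in S_c(k-l)\}$, where the new base points $x'_k$ lie in a compact set. Passing to a limit, we obtain $x\in X$ and a probability measure on $E_c(x)$ which gives mass $O(\varrho^\theta)$ to balls of radius $\varrho$. So $\dim_HE_c(x)\ge\theta$.

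By \eqref{eq:dense} we can write $g_tu_{A_0}\Z^d=gx$ with $g$ arbitrarily close to $I$. By \eqref{eq:hol} and \eqref{eq:dani}, we then have $L\ge c'$ on $A_0+2^{-t}\varphi_g(E_c(x))$. As $\varphi_g$ is bi-Lipschitz, $\delta(c')\ge\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The formula follows from Proposition~\ref{prop:sandwich} and the continuity of $\min\{\kappa,1/4\}$. The regularity assertions then follow from Theorem~\ref{thm:escape}. Finally, $\delta$ is non-increasing and vanishes for large $c$, and it tends to $D$ as $c\to0$ by Schmidt's theorem \cite{Sc}. This gives the interval $(0,c_*)$.
\end{proof}

\section{Application: Hall's ray}\label{sec:hall}

To hit a prescribed value of $L$ we need to steer orbits in the neutral directions $M$. The Sobolev regularity of the leading eigenfunction makes this possible.

Fix $c<c_2<c_1<c_*$. We use the operators and paths for the parameter $c_1$, with $\eta>\kappa(c_1)$. Put $r=N^{\kappa(c_1)}$ and $\cP=\cR_{c_1}(r)$. This is a positive operator with $\|\cP\|_\ess<1$. Let $\cQ$ be its spectral projection at $1$.

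\begin{lemma}\label{lem:rec}
There is a nonzero $\psi\in H^s$ with $\psi\ge0$ and $\cP\psi=\psi$ which has the following property. If $F\in H^s$ satisfies $0\le F\le\psi$ and $\cQ F\ne0$, then
\[ \sum_lr^l\int_E\cU_lF=\infty\]
for every set $E\subset\{\psi>0\}$ of positive measure.
\end{lemma}

\begin{proof}
The series $\sum Z_lz^l$ has non-negative coefficients and radius of convergence $r$. By Pringsheim's theorem, $z=r$ is a pole of $(I-\cR_{c_1}(z))^{-1}$, of order $p$ say. The limit of $(r-z)^p(I-\cR_{c_1}(z))^{-1}$ as $z\uparrow r$ is a nonzero positive operator whose range is fixed by $\cP$. So nonzero non-negative fixed vectors exist.

For such a vector $\psi$, let $V_\psi$ be the space of fixed vectors vanishing almost everywhere outside $\{\psi>0\}$. It is finite-dimensional. Choose $\psi$ with $\dim V_\psi$ minimal. If $\psi'$ is a nonzero fixed vector with $0\le\psi'\le\psi$, then $V_{\psi'}=V_\psi$. Hence $\psi'>0$ almost everywhere on $\{\psi>0\}$.

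Now let $F$ be as in the statement. For $0<t<1$ we have
\[ 0\le(1-t)\sum_jt^j\cP^jF\le\psi .\]
So the meromorphic function $(I-t\cP)^{-1}F$ has at most a simple pole at $t=1$, and the expression above converges to $\cQ F$ as $t\uparrow1$. Thus $\cQ F$ is a nonzero fixed vector between $0$ and $\psi$, and so $\int_E\cQ F>0$. It follows that $\sum_j\int_E\cP^jF=\infty$. Finally, $\sum_j\cP^jF=\sum_lr^l\cU_lF$, since all terms are non-negative.
\end{proof}

Given $y_*\in X$, an \emph{$\eps$-loop with drift $\zeta\in M$} is a pair $(y,t)$ such that
\[ t\ge1/\eps,\qquad y\in S_{c_2}(t),\qquad \dist(y,y_*)\le\eps,\qquad \dist(g_ty,\zeta y_*)\le\eps .\]

\begin{proposition}\label{prop:loops}
There are $y_*\in X$ and a compact neighbourhood $V$ of $I$ in $M$ such that the following holds for every $\eps>0$.
\begin{enumerate}[(a)]
\item Every $\zeta\in V$ is the drift of some $\eps$-loop.
\item If $\theta<\delta(c_1)$, then there are arbitrarily large $t$ with
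\[ \mu\{y:(y,t)\text{ is an $\eps$-loop with drift }I\}\ge2^{-(D-\theta)t}.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Call $F\in H^s$ \emph{recurrent} if $0\le F\le\psi$ and $\cQ F\ne0$. By Lemma~\ref{lem:rec}, for recurrent $F$ every subset of $\{\psi>0\}$ of positive measure has a subset of positive measure which is carried into $\{F>0\}$ by a single path. This path can be taken arbitrarily long.

Let $\eps>0$. Expand $\psi=\cP^j\psi$ for large $j$ as a sum over paths, and multiply by a fine Lipschitz partition of unity. Grouped by path length, the series converges in $H^s$. Since $\cQ\psi=\psi$, one of its terms $F$ is recurrent. Associated with this term are a pair $(k,a)$ with $kT\ge2t_0$ and a point $y_\eps$, such that whenever $F(x)>0$:
\begin{itemize}
\item $(k,a)$ is a path from $x$ to a point of $\{\psi>0\}$;
\item $\dist(g_{t_0}u_Ax,y_\eps)\le\eps$ for all $A\in Q_k(a)$.
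\end{itemize}
The points $y_\eps$ lie within $\eps$ of $K_{c_1}$. Passing to a limit point $y_*$ as $\eps\to0$, we may take $y_\eps=y_*$ for all $\eps$. Let $F^0$ and $(k^0,a^0)$ be the objects obtained for $\eps=1$. For general $\eps$ put $E=h_{k,a}\{F>0\}$, a subset of $\{\psi>0\}$ of positive measure.

(a) The integral formula for the $H^s$ norm in terms of differences shows that $\|f^+\|_{H^s}\le C\|f\|_{H^s}$ for real $f$. Translations act strongly continuously on $H^s$. Hence
\[ F^\zeta(x)=\min\{F^0(x),F^0(\zeta^{-1}x)\}\]
tends to $F^0$ in $H^s$ as $\zeta\to I$. So $F^\zeta$ is recurrent for all $\zeta$ in a neighbourhood $V$ of $I$ which does not depend on $\eps$.

Let $\zeta\in V$. A long path carries part of $E$ onto a set $E'\subset\{F^\zeta>0\}$ of positive measure. The set $h_{k^0,a^0}\zeta^{-1}E'$ lies in $\{\psi>0\}$, so another path carries part of it into $\{F>0\}$. We thus find $x'\in E'$ and two paths:
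\begin{itemize}
\item the first starts in $\{F>0\}$ with $(k,a)$, arrives at $x'$, and ends with $(k^0,a^0)$;
\item the second starts at $\zeta^{-1}x'$ with $(k^0,a^0)$, arrives in $\{F>0\}$, and ends with $(k,a)$.
\end{itemize}
Take $B$ in the cube of the second path, so that $B\in Q_{k^0}(a^0)$. Put
\[ y_1=g_{t_0}u_Bx',\qquad y_2=g_{t_0}u_B\zeta^{-1}x'.\]
By Lemma~\ref{lem:paths}(a), the backward orbit of $y_1$ stays in $K_{c_1}$ up to a time $t_1$, as large as we wish, at which it is within $\eps$ of $y_*$. Likewise the forward orbit of $y_2$ stays in $K_{c_1}$ up to a time $t_2$ at which it is within $\eps$ of $y_*$.

Now $\zeta y_2=u_{B'}y_1$ with $|B'|\le C_T\dist(\zeta,I)$. The backward orbit of this point approaches that of $y_1$ exponentially fast. Its forward orbit is the $\zeta$-translate of that of $y_2$. If $V$ is small in terms of $c_1-c_2$, then $(g_{-t_1}\zeta y_2,\,t_1+t_2)$ is therefore a $C\eps$-loop with drift $\zeta$. As $\eps$ was arbitrary, (a) follows.

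(b) The truncations $\min\{F,K\}$ converge to $F$ in $H^s$ as $K\to\infty$, so one of them, $F'$, is recurrent. By Lemma~\ref{lem:rec},
\[ \int_E\cU_lF'\ge r^{-l}l^{-2}\]
for infinitely many $l$. Take a path of length $l$ from $E$ to $\{F>0\}$, and add $(k,a)$ at both ends. If the extended path starts at $x$ and $A$ lies in its cube, then $(g_{t_0}u_Ax,(l+k)T)$ is an $\eps$-loop with drift $I$, provided $l$ is large. The pairs $(x,A)$ arising in this way have measure at least $K^{-1}N^{-2kD}r^{-l}l^{-2}$. Since $\mu$ is invariant and $r=N^{D-\delta(c_1)}$, assertion (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Since $\delta$ is continuous at $c$ and $c_1>c$ is arbitrary, it suffices to show that $\dim_H\{L=c\}\ge\theta$ whenever $0<\theta<\delta(c_1)$.

Fix a nonzero $v\in y_*$. As $mn>1$, one of the two diagonal blocks has size at least $2$. So there is a traceless block diagonal matrix $\Xi$ with $\Xi v=-v$. Put $\zeta_\sigma=\exp(\sigma\Xi)$, and choose $\sigma_*>0$ with $\sys(\zeta_\sigma y_*)<c/2$ for all $\sigma\ge\sigma_*$. Let $M_0\subset M$ be a compact neighbourhood of $\{\zeta_\sigma:0\le\sigma\le\sigma_*+1\}$. The implied constants below are uniform over $M_0$ and $V$.

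\smallskip
\emph{Following a loop.} Say that $x$ is in \emph{position} $\zeta\in M_0$ with \emph{error} $\eps$ if $\dist(x,\zeta y_*)\le\eps$. Let $(y,t)$ be an $\eps'$-loop with drift $\tilde\zeta\in V$, where $\eps'=O(\eps)$ and $\eps$ is small. Then $x=g\zeta y$ with $\dist(g,I)=O(\eps)$. Write $g=u_{-B}p$ with $p\in P$, and let $\zeta'$ be the block diagonal part of $p\zeta$. Then $u_Bx=p\zeta y$, and
\begin{equation}\label{eq:follow}
|B|+\dist(\zeta',\zeta)=O(\eps),\qquad \dist(g_\tau u_Bx,\zeta'g_\tau y)=O(2^{-\tau}\eps)\quad(\tau\ge0).
\end{equation}
We say that we \emph{follow} the loop when we pass from $x$ to $g_tu_Bx$. The new point is in position $\zeta'\tilde\zeta$ with error $O(\eps')$, because $2^{-t}\le\eps'$. Thus errors do not accumulate. Since the metric on $G$ is right-invariant, the deviations $\dist(\zeta',\zeta)$ in successive positions at most add up.

\smallskip
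\emph{Three moves.} Choose a decreasing sequence of small numbers $\sigma_i\to0$, and put $\eps_i=\sigma_i^2$. The moves of stage $i$ use only $\eps_i$-loops.

A \emph{correction} returns the position to a neighbourhood of $I$. Fix finitely many loops whose drifts are $\eps_i$-dense in $V$, and let $t_i'$ be their maximal length. From a position $\zeta$ near $I$, follow the loop whose drift is closest to $\zeta^{-1}$. After two consecutive corrections, the position is within $O(\eps_i)$ of $I$ and the error is $O(\eps_i)$. If the error is already $O(\eps_i)$, one correction suffices.

An \emph{excursion} brings $\sys$ close to $c$. Write $\sigma=\sigma_i$, and let $\Gamma_\pm$ be the orbit segments of two loops with drifts $\zeta_{\pm\sigma}$. Let $\lambda_j$ be the minimum of $\sys$ on
\[ \bigcup_{0\le l<j}\bigl(\zeta_{l\sigma}\Gamma_+\cup\zeta_{(l+1)\sigma}\Gamma_-\bigr).\]
Then $\lambda_1\ge c_2e^{-O(\sigma)}>c$ and $\lambda_j\ge\lambda_{j+1}\ge e^{-O(\sigma)}\lambda_j$. Also $\lambda_j<c$ once $(j-1)\sigma\ge\sigma_*$. So the last $j$ with $\lambda_j\ge c$ satisfies $\lambda_j=c+O(\sigma)$ and $j\sigma\le\sigma_*+\sigma$. Starting within $O(\eps_i)$ of position $I$, follow $\Gamma_+$ exactly $j$ times and then $\Gamma_-$ exactly $j$ times. The positions differ from the intended ones, $\zeta_{l\sigma}$, by $O(j\eps_i)=O(\sigma)$. Hence the minimum of $\sys$ along the way is $c+O(\sigma)$, and the final position is within $O(\sigma)$ of $I$.

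A \emph{branching} provides the dimension. Apply Proposition~\ref{prop:loops}(b) with an exponent larger than $\theta$, and use Fubini's theorem in the local coordinates $u_Ap\,y_*$. We obtain $t_i\ge i\,t_i'$ and at least $2^{\theta t_i}$ loops $(u_Ap\,y_*,t_i)$ with drift $I$. They share the same $p\in P$, and their matrices $A$ are small and $2^{-t_i}$-separated. From a position near $I$, follow any one of them. By \eqref{eq:hol}, the matrices $B$ for different choices are separated by a fixed multiple of $2^{-t_i}$.

\smallskip
\emph{The construction.} By \eqref{eq:dense}, we may start from a point $g_{\tau_1}u_{A_0}\Z^d$ in position $I$ with error $\eps_1$. Stage $i$ consists of two corrections, one excursion, and then $n_i$ repetitions of a correction followed by a branching. Choose $n_i$ so that $n_it_i$ exceeds $i$ times the maximal total length of three corrections, one excursion and one branching of stage $i+1$. The branchings completed by time $\tau$ then have total length $(1-o(1))\tau$, uniformly in the choices made.

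Let the $j$-th loop be entered at time $\tau_j$ from the point $x_j$, using the matrix $B_j$. Put
\[ A=A_0+\sum_j2^{-\tau_j}B_j .\]
For $0\le t\le\tau_{j+1}-\tau_j$ we have
\[ g_{\tau_j+t}u_A\Z^d=u_{B}\,g_tu_{B_j}x_j,\qquad |B|\le\sum_{j'>j}2^{\tau_{j+1}-\tau_{j'}}|B_{j'}| ,\]
and this bound tends to $0$ as $j\to\infty$. By \eqref{eq:follow}, the orbit of $u_A\Z^d$ is therefore asymptotic to the sequence of translated loops $\zeta'g_\tau y$. During corrections and branchings $\zeta'\to I$, so $\sys\ge c_2-o(1)$ there. During the excursions the minimum of $\sys$ tends to $c$. Hence $L(A)=c$ by \eqref{eq:dani}.

Finally, make the choices at all branchings independently and uniformly, and let $\nu$ be the law of $A$. Suppose two sequences of choices first differ at a branching which ends at time $\tau$. The later terms contribute only $O(\eps_1)2^{-\tau}$ to $A$, so for $\eps_1$ small the resulting matrices are separated by a fixed multiple of $2^{-\tau}$. It follows that every ball of radius $2^{-\tau}$ has $\nu$-measure at most $2^{-\theta\tau(1-o(1))}$. The mass distribution principle gives $\dim_H\{L=c\}\ge\theta$.

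Since $L(0)=0$, the spectrum contains $[0,c_*)$.
\end{proof}

\end{document}
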